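\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate,hyperref}

\newcommand{\CC}{\mathbb{C}} \newcommand{\RR}{\mathbb{R}} \newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}} \newcommand{\PP}{\mathbb{P}} \newcommand{\DD}{\mathbb{D}}
\newcommand{\kca}{\mathcal{K}} \newcommand{\cca}{\mathcal{C}}
\newcommand{\im}{\mathrm{i}} \newcommand{\ddb}{\im\partial\bar\partial}
\newcommand{\tr}{\operatorname{tr}} \newcommand{\Rea}{\operatorname{Re}}
\newcommand{\trat}{\tau_{\rm rat}} \newcommand{\wt}{\widetilde}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title[The existence time of the pluriclosed flow]{The existence time of the pluriclosed flow on iterated K\"ahler fibrations}
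\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Streets and Tian conjectured that the pluriclosed flow exists as long as its Aeppli class is positive. We prove this, in all dimensions and for arbitrary initial metrics, on a class of compact complex manifolds which is closed under products, submanifolds, blow-ups and locally K\"ahler fibrations, with singular fibres allowed. The class contains all K\"ahler, homogeneous and affine manifolds and all surfaces. The proof rests on a heat equation for the area of holomorphic discs. It yields a Schwarz lemma with no curvature assumption, valid on every compact pluriclosed manifold.
\end{abstract}

\tableofcontents

\section{Introduction}\label{intro}

Let $M$ be a compact connected complex manifold of dimension $n$. A Hermitian metric $\omega$ on $M$ is {\it pluriclosed} if $\partial\bar\partial\omega=0$. The {\it pluriclosed flow} $\partial_t\omega=-(\rho^B)^{1,1}$ of \cite{ST10}, where $\rho^B$ is the Bismut Ricci form, preserves this condition and extends the K\"ahler--Ricci flow. If $\rho_0$ is the Chern Ricci form of $\omega_0$, then the Aeppli class of $\omega_t$ is $[\omega_0]-t[\rho_0]$. The maximal existence time therefore satisfies $T_{\max}\leq\tau^*\leq\trat$, where
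\begin{align*}
\tau^*&:=\sup\{t>0:[\omega_0]-t[\rho_0]\mbox{ contains a pluriclosed metric}\},\\
\trat&:=\inf\left\{\tfrac{\int f^*\omega_0}{\int f^*\rho_0}\;:\; f:\PP^1\to M\mbox{ holomorphic},\ \textstyle\int f^*\rho_0>0\right\},
\end{align*}
and $\inf\emptyset=\infty$. The basic conjecture on this flow, due to Streets and Tian \cite[Conjecture 5.2]{ST13}, is that $T_{\max}=\tau^*$.

On a compact semisimple Lie group, Lauret and Montedoro \cite{LM} reduced the flow of left and $\operatorname{Ad}(T)$-invariant metrics to an ODE system whose solutions converge. Without symmetry, the cases of the conjecture found in the literature include the following:
\begin{enumerate}[(a)]
\item Manifolds with a Hermitian metric of nonpositive bisectional curvature \cite{Str16}.
\item Bismut flat manifolds and minimal non-K\"ahler surfaces of nonnegative Kodaira dimension \cite{GJS} (see also \cite{Brb}).
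\item Oeljeklaus--Toma manifolds \cite{SW}; nilmanifolds, some solvmanifolds, and some torus bundles over nonpositively curved K\"ahler manifolds \cite{FSV}.
\item All K\"ahler manifolds, by a recent theorem of Streets \cite{Str26}.
\end{enumerate}
The proofs of (a)--(c) use a background metric with special curvature, and that of (d) uses a global K\"ahler metric. Neither ingredient is preserved by the usual ways of constructing non-K\"ahler manifolds.

We call a holomorphic map $\pi:X\to Y$ {\it locally K\"ahler} if every point of $Y$ has a neighbourhood whose preimage admits a K\"ahler metric. Such a map need not be surjective or submersive. Let $\kca$ be the smallest class of compact connected complex manifolds which contains
\begin{enumerate}[(K1)]
\item every $X$ with a Hermitian metric $h$ whose Chern curvature is bounded above by a closed real $(1,1)$-form $\kappa$, in the sense that
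\begin{equation}\label{curv}
R^h(V,\bar V,W,\bar W)\leq\kappa(V,\bar V)|W|_h^2, \qquad\forall V,W;
\end{equation}
\item every $X$ with a regular covering that carries a K\"ahler form $\eta+\ddb\varphi$, where $\eta$ is closed and bounded and $\varphi$ has exponential growth (see \S\ref{preli});
\item every compact complex surface;
\end{enumerate}
and which is closed under the following operations:
\begin{enumerate}[(K1)]\setcounter{enumi}{3}
\item products, and quotients by free actions of finite groups;
\item passing from $Y$ to $X$, whenever there is a locally K\"ahler map $X\to Y$.
\end{enumerate}

\begin{theorem}\label{main}
For every pluriclosed metric $\omega_0$ on a manifold $M\in\kca$, one has $T_{\max}=\tau^*=\trat$.
\end{theorem}

The point of the theorem is (K5), which can be iterated. It applies to embeddings, to blow-ups and other projective morphisms, to fibre bundles with K\"ahler fibre, and to all maps with fibres of dimension at most one. Thus the conjecture holds on any tower of torus bundles over any K\"ahler manifold, on any elliptic fibration with one-dimensional fibres over a K\"ahler manifold or a surface, and on all submanifolds and blow-ups of these. The starting families are also large (see Example \ref{ex}). For instance, the flow is immortal for every pluriclosed metric, invariant or not, on a compact Lie group with any left-invariant complex structure.

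Theorem \ref{main} is a consequence of the following estimates, in which $M$ is arbitrary.

\begin{theorem}\label{schwarz}
Let $\omega_t$, $t\in[0,T)$, be a pluriclosed flow on a compact complex manifold $M$, with $T<\trat$.
\begin{enumerate}[{\rm (i)}]
\item For every holomorphic map $F:M\to X$ with $X\in\kca$ and every Hermitian metric $\omega_X$ on $X$, there is a constant $C$ such that $F^*\omega_X\leq C\omega_t$ on $[0,T)$.
\item There is $c>0$ such that $\omega_t^n\geq c\,\omega_0^n$ on $[0,T)$.
\end{enumerate}
\end{theorem}

We do not prove the conjecture for all compact pluriclosed manifolds. Remark \ref{limit} explains where the method stops.

The proof is a maximum principle on the space of holomorphic discs. Deform a disc along a holomorphic frame which is unitary on its boundary. Up to an explicit constant, the trace of the second variation of area then equals the derivative of the area along the flow (Lemma \ref{heat}). We deduce that discs of small area form a normal family, uniformly up to time $T$, and then that the heat potential of every closed $(1,1)$-form stays bounded. This last argument can be localized over the base of a fibration, which gives (K5).

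Extremal discs, boundary-unitary frames and the second variation formula in the K\"ahler case are not new. They appear in recent work on rational curves and on Kobayashi's ampleness conjecture by Du, Guo and Xie \cite{DGX}, OpenAI \cite{OAI}, and Li, Sun, Wang and Zhou \cite{LSWZ}; see also \cite{Iwa}, which includes an approach through the K\"ahler--Ricci flow. The frames go back to \cite{WM,BR}. Ivashkovich \cite{Iva} used the fact that pluriclosed area is harmonic in holomorphic families, up to boundary terms. Our contribution is the link with the pluriclosed flow and the estimates of \S\S\ref{closed-sec}--\ref{cover-sec}.

\section{Pluriclosed flow}\label{preli}

From now on, $\omega_t=\im g_{j\bar k}dz^j\wedge d\bar z^k$, $t\in[0,T)$, is a pluriclosed flow on $M$ with $T<\trat$; in particular, $T$ is finite. For a form $\eta=\im\eta_{j\bar k}dz^j\wedge d\bar z^k$ we write $\eta(V,\bar W)=\eta_{j\bar k}V^j\bar W^k$, and we set
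$$
\Delta:=\tr_g\ddb,\quad \Box:=\partial_t-\Delta,\quad
\Theta_{jp\bar q}:=\partial_jg_{p\bar q}-\partial_pg_{j\bar q},\quad \theta_j:=g^{p\bar q}\Theta_{jp\bar q}.
$$
The flow has the two expressions (see \cite{ST10})
\begin{equation}\label{PF}
\partial_tg_{j\bar k}=\partial_j\partial_{\bar k}\log\det g-\partial_{\bar k}\theta_j-\partial_j\bar\theta_k=-S_{j\bar k}+Q_{j\bar k},
\end{equation}
where $S$ is the second Chern Ricci tensor and $Q(V,\bar V)=|\Theta(V,\cdot,\cdot)|^2$.

On a regular covering of a compact manifold, a tensor is called {\it bounded} if it is smooth and all its covariant derivatives, including the tensor itself, are bounded for a lifted metric. A smooth function has {\it exponential growth} if its derivatives of order at most two are $O(e^{Cd})$, where $d$ is the distance to a fixed point.

Let $\eta$ be a bounded real $(1,1)$-form on a regular covering $\wt M$ of $M$. Its {\it heat potential} $u_\eta$ is the solution to
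$$
\Box u_\eta=\tr_g\eta,\qquad u_\eta(\cdot,0)=0,
$$
which is bounded, with all derivatives, on $\wt M\times[0,t]$ for each $t<T$. The maximum principle holds on these sets for functions bounded above.

\begin{lemma}\label{bochner}
\quad
\begin{enumerate}[{\rm (i)}]
\item If $F:M\to(X,h)$ is holomorphic and $\kappa$ is a real $(1,1)$-form satisfying \eqref{curv}, not necessarily closed, then $\tr_gF^*\omega_h\leq C\exp(u_{F^*\kappa})$.
\item If $w$ is real and $\Box w=0$, then $\Box|\partial w|_g^2\leq0$.
\item $\log(\omega_t^n/\omega_0^n)\geq-u_{\rho_0}$.
\end{enumerate}
\end{lemma}

\begin{remark}
These computations are known (cf.\ \cite{Str16,FSV}). If $X$ is compact, then part (i) always applies with $\kappa$ a large multiple of $\omega_h$.
\end{remark}

\begin{proof}
We use Chern connections. Let $e:=|dF|^2=\tr_gF^*\omega_h$. In the Bochner formula for the holomorphic section $dF$, the term containing $S$ cancels against \eqref{PF}. Since $Q\geq0$, we get $\Box e\leq-|\nabla dF|^2+e\tr_gF^*\kappa$. As $|\partial e|^2\leq e|\nabla dF|^2$, it follows that $\Box\log e\leq\tr_gF^*\kappa$ where $e>0$, which proves (i).

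For (ii), we have $\partial_tw_j=g^{p\bar q}(\nabla_p\nabla_{\bar q}w_j-\Theta_{jp}^lw_{l\bar q})$. If $V$ is the vector dual to $\partial w$, the same cancellation gives
$$
\Box|\partial w|^2\leq-|\nabla\partial w|^2-|\bar\partial\partial w|^2-|\Theta(V,\cdot,\cdot)|^2+2|\Theta(V,\cdot,\cdot)|\,|\bar\partial\partial w|\leq0.
$$
Finally, $\Box\log(\omega_t^n/\omega_0^n)=\tr_gQ-\tr_g\rho_0$, which gives (iii).
\end{proof}

We shall use the following regularity theorem (see \cite[Chapter 9]{GS}, based on \cite{Str16}): {\it if $T<\tau^*$ and $\omega_t\geq c\,\omega_0$ on $[0,T)$ for some $c>0$, then the flow extends smoothly past $T$.} The lower bound already implies that $T<\tau^*$. Indeed, $\omega_t-(T'-t)\rho_0$ is then positive when $t<T<T'$ are close enough, and it represents $[\omega_0]-T'[\rho_0]$.

A holomorphic map $F$ from $M$ to a compact manifold $X$ will be called {\it uniformly Lipschitz} if $F^*\omega_X\leq C\omega_t$ on $[0,T)$.

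\section{Holomorphic discs}\label{disc-sec}

A {\it disc} is a holomorphic map $f$ of finite area from the unit disc $\DD$ to $M$, or to a covering of $M$. For a real $(1,1)$-form $\eta$, we set
$$
A_t(f):=\frac1{2\pi}\int_\DD f^*\omega_t,\qquad
N_\eta(f):=\frac1{2\pi}\int_\DD\log\frac1{|z|^2}\,f^*\eta,\qquad f_r(z):=f(rz),
$$
and we denote by $\oint$ the mean value over $\partial\DD$. Green's formula reads $v(f(0))+N_{\ddb v}(f)=\oint v(f)$ if $f$ is continuous on $\overline\DD$. For bounded $\eta$, the tail of the integral $N_\eta$ is controlled by the area:
\begin{equation}\label{dil}
|N_\eta(f)-N_\eta(f_r)|\leq C(1-r)A_0(f),\qquad \tfrac12\leq r<1.
\end{equation}
Hence, for locally uniform convergence of discs with bounded area, $N_\eta$ is continuous and $A_t$ is lower semicontinuous.

The $\omega_0$-areas of rational curves have a positive lower bound. By the definition of $\trat$, the area of such a curve at a time $t<T$ is at least $1-T/\trat$ times its initial area. We can thus fix $\epsilon>0$ such that $\frac1{2\pi}\int f^*\omega_t>2\epsilon$ for all nonconstant $f:\PP^1\to M$ and all $t<T$.

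\begin{lemma}\label{brody}
For each $t_2<T$ there is $C$ such that $(1-|z|)|f'(z)|_{g_0}\leq C$ for every disc with $A_t(f)\leq2\epsilon$ for some $t\leq t_2$.
\end{lemma}

\begin{proof}
Otherwise, Brody's reparametrization produces a nonconstant map $\CC\to M$ of normalized area at most $2\epsilon$ at some time $t\leq t_2$. It extends to $\PP^1$ by the removal of singularities for curves of finite area (see \cite[Chapter III]{Hum}), a contradiction.
\end{proof}

We call a disc {\it regular} if $(1-|z|)|f'|_{g_0}$ is bounded and $A_0(f)-A_0(f_r)=O(1-r)$. Fix a regular disc $f$, a time $t$ and an integer $k\geq1$. By Lemma \ref{family} in the appendix, $f$ is continuous on $\overline\DD$, and $f^*TM$ has a holomorphic frame $v_1,\dots,v_n$ which is $g_t$-unitary on $\partial\DD$. Moreover, there are holomorphic families of discs $f^j_w$, all with the same $(k-1)$-jet at $0$ as $f$, such that $f_0^j=f$ and $\partial_wf^j_w|_{w=0}=z^kv_j$. For a functional $\Psi$ on discs, we define
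$$
L_k\Psi(f):=\sum_{j=1}^n\partial_w\partial_{\bar w}\big|_{w=0}\Psi(f^j_w).
$$

\begin{lemma}\label{heat}
For every regular disc $f$,
$$
L_kA_t(f)=\partial_tA_t(f)+kn.
$$
If $\eta$ is a closed real $(1,1)$-form near $f(\overline\DD)$, then $L_kN_\eta(f)=\oint(\tr_g\eta)(f)$.
\end{lemma}

\begin{proof}
Let $f_w$ be one of the families and $W=\partial_wf_w$. The pull-back of $\omega_t$ by $(z,w)\mapsto f_w(z)$ is $\partial\bar\partial$-closed, which means that
\begin{equation}\label{second}
\partial_w\partial_{\bar w}|f_w'|^2=\partial_z\partial_{\bar z}|W|^2+2\Rea\partial_{\bar z}\big(\Theta(W,f_w',\bar W)\big).
\end{equation}
Let $G$ be the Gram matrix of the frame, and let $G^{jl}$ be the components of $g^{-1}$ in this frame. By \eqref{PF},
$$
\partial_t|f'|^2=\partial_z\partial_{\bar z}\log\det G+2\Rea\partial_{\bar z}\sum G^{jl}\Theta(v_j,f',\bar v_l).
$$
Therefore $L_kA_t-\partial_tA_t$ is the integral over $\DD$, with respect to $\frac1\pi dx\,dy$, of
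$$
\partial_z\partial_{\bar z}\big(n|z|^{2k}+E\big)+2\Rea\partial_{\bar z}E',
$$
where
\begin{align*}
E&:=(|z|^{2k}-1)(\tr G-n)+(\tr G-n-\log\det G),\\
E'&:=\textstyle\sum(|z|^{2k}\delta^{jl}-G^{jl})\,\Theta(v_j,f',\bar v_l).
\end{align*}
The term $n|z|^{2k}$ contributes $kn$. To treat the others, put $Y:=|G-I|+1-|z|$. Since $G-I\in W^{1,2}_0(\DD)$, Hardy's inequality gives $Y/(1-|z|)\in L^2$. Moreover,
$$
|\nabla E|+|E'|\leq CY\,(1+|\nabla G|+|f'|),
$$
and the last factor is in $L^2$. Take a radial cutoff whose gradient is supported in $\{1-|z|\leq2\delta\}$ and is $O((1-|z|)^{-1})$. Integrating by parts against it and letting $\delta\to0$, we see that $E$ and $E'$ contribute nothing.

For a closed form $\eta$, formula \eqref{second} holds with $\eta$ in place of $\omega_t$ and without the last term. As $W(0)=0$, Green's formula gives $L_kN_\eta=\oint\sum_j\eta(v_j,\bar v_j)=\oint\tr_g\eta$.
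\end{proof}

We now show that the constant in Lemma \ref{brody} does not blow up at time $T$, provided that the area is small enough.

\begin{proposition}\label{normal}
There exist $a,D>0$ and $t_0<T$ such that every disc with $A_t(f)\leq a$ for some $t\in[t_0,T)$ satisfies $(1-|z|)|f'(z)|_{g_0}\leq D$.
\end{proposition}

\begin{proof}
Choose $t_0$ with $(2n+1)(T-t_0)\leq\epsilon/4$. By Lemma \ref{brody}, there is $D$ such that $|f'(0)|_{g_0}\leq D/2$ whenever $A_{t_0}(f)\leq2\epsilon$. For $t_2<T$, we minimize
$$
J(f,t):=A_t(f)+(2n+1)(t-t_0)+\epsilon\left(1-\tfrac1D|f'(0)|_{g_0}\right)_+
$$
over all discs and all $t\in[t_0,t_2]$. Constant discs show that $\inf J\leq\epsilon$. By Lemma \ref{brody}, the infimum is attained at some pair $(f,t)$. Comparison with $(f_r,t)$ shows that $f$ is regular.

The families defining $L_2$ preserve $f(0)$ and $f'(0)$, so $\partial_tJ-L_2J=1$ by Lemma \ref{heat}. If $t>t_0$, this contradicts $\partial_tJ\leq0\leq L_2J$. Hence $t=t_0$, and $\min J\geq\epsilon/2$ by the choice of $D$.

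Consequently, if $A_t(f)\leq a:=\epsilon/5$, then the last term of $J$ is positive, that is, $|f'(0)|_{g_0}<D$. The estimate at other points follows by composing with automorphisms of $\DD$.
\end{proof}

A disc with $A_t(f)\leq a$, where $t\geq t_0$, will be called {\it $t$-small}. Let $\kappa\geq0$ be a fixed form on $M$, and suppose that $\kappa\leq\Lambda\omega_t$. Split the integral $N_\kappa$ at $|z|=1-(2+\Lambda)^{-1}$, and use Proposition \ref{normal} inside and the area outside. This gives
\begin{equation}\label{log}
N_\kappa(f)\leq C\log(2+\Lambda)\qquad\mbox{for every $t$-small disc $f$},
\end{equation}
where $C$ is independent of $t$ and $\Lambda$.

\section{Closed forms}\label{closed-sec}

Fix $t_0\leq t_1<t_2<T$. Let $V$ be an open subset of a regular covering $\wt M$, and let $\eta$ be a bounded closed real $(1,1)$-form on $V$. Let $u$ be a function on $V\times[t_1,t_2]$, bounded with all its derivatives, such that $\Box u\leq\tr_g\eta$. For discs in $V$ and $K>0$, we define
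\begin{align*}
\Psi_t(f)&:=u(f(0),t)+N_{\eta+\ddb u}(f)=\lim_{r\to1}\oint u(f_r,t)+N_\eta(f),\\
J(f,t)&:=\Psi_t(f)-K\big(A_t(f)+(n+1)(t-t_1)\big).
\end{align*}
On the constant disc at $x$, the value of $\Psi_t$ is $u(x,t)$.

\begin{lemma}\label{maxp}
Consider the pairs $(f,t)$ such that $t\in[t_1,t_2]$ and $f$ is a $t$-small disc in $V$ with a given center $f(0)=x$. If $J$ attains its maximum at a pair with $A_t(f)<a$ and $\overline{f(\DD)}\subset V$, then $t=t_1$.
\end{lemma}

\begin{proof}
Comparing with $f_r$ and using \eqref{dil}, we see that $f$ is regular. The discs defining $L_1$ are competitors for small $w$, so $L_1J\leq0$. By Green's formula and Lemma \ref{heat},
$$
\partial_tJ-L_1J=\oint(\Box u-\tr_g\eta)(f)-K<0.
$$
Thus $\partial_tJ<0$, which is only possible if $t=t_1$.
\end{proof}

We also need to restrict discs to subdomains. Let $\mu_\zeta$ be an automorphism of $\DD$ taking $0$ to $\zeta$. For a simply connected domain $\Omega\subset\DD$ containing $0$, let $\mu_\Omega:(\DD,0)\to(\Omega,0)$ be a Riemann map and $\sigma_\Omega$ the harmonic measure at $0$. The Green functions satisfy
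$$
G_\DD(0,\cdot)=G_\Omega(0,\cdot)+\int_{\partial\Omega\cap\DD}G_\DD(\zeta,\cdot)\,d\sigma_\Omega(\zeta),
$$
and therefore
\begin{equation}\label{cut}
\Psi_t(f)-\Psi_t(f\circ\mu_\Omega)=\int_{\partial\Omega\cap\DD}\big(\Psi_t(f\circ\mu_\zeta)-u(f(\zeta),t)\big)\,d\sigma_\Omega(\zeta).
\end{equation}

\begin{theorem}\label{closed}
If $\eta$ is a bounded closed real $(1,1)$-form on a regular covering $\wt M$ of $M$, then $|u_\eta|$ is uniformly bounded on $\wt M\times[0,T)$.
\end{theorem}

\begin{proof}
Take $V=\wt M$ and $u=u_\eta$, and fix $t_1\geq t_0$ with $(n+1)(T-t_1)\leq a/32$. Constants denoted by $C$ are independent of $t_2$. Let $m$ be the supremum of $|\Psi_t(f)|$ over all $t\in[t_1,t_2]$ and all $t$-small discs. Let $m'$ be the same supremum over the discs with $A_t(f)\leq a/32$. Both are finite by \eqref{log}, and $|u|\leq m'$ for these times. We may assume that $m>0$.

We first claim that
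\begin{equation}\label{m1}
m'\leq C+\tfrac14m.
\end{equation}
Fix a center $x$ and put $K=4m/a$. By Proposition \ref{normal}, $J$ attains its maximum. Comparison with the constant disc at time $t_1$ shows that a maximizer has $KA_t(f)\leq2m$, so $A_t(f)<a$. By Lemma \ref{maxp}, the maximum is attained at time $t_1$, and hence $J\leq C$ uniformly in $x$. If $A_t(f)\leq a/32$, this gives $\Psi_t(f)\leq C+Ka/16=C+m/4$. The same argument applies to $-\eta$, which proves \eqref{m1}.

Secondly, we claim that
\begin{equation}\label{m2}
m\leq C+2m'.
\end{equation}
Let $f$ be $t$-small and set $H(z):=\Psi_t(f\circ\mu_z)$, so that $|H|\leq m$. For $\zeta\in\partial\DD$, let $\Omega_\zeta:=\{z\in\DD:|z-\zeta|<s\}$. The mean over $\zeta$ of the area of $f|_{\Omega_\zeta}$ is at most $sa$. If $s=1/192$, this area is therefore at most $a/32$, except for $\zeta$ in a set of normalized measure at most $1/6$.

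Fix $r<1$ so close to $1$ that $\partial\Omega_\zeta\cap\DD$ has harmonic measure at most $1/6$ in $\Omega_\zeta$, as seen from $r\zeta$. Applying \eqref{cut} to $f\circ\mu_{r\zeta}$, we get $|H(r\zeta)|\leq m'+m/3$ for the nonexceptional $\zeta$. On the other hand, \eqref{cut} for $\Omega=r\DD$ says that
$$
H(0)=N_\eta(f_r)+\oint H(r\zeta),
$$
and $|N_\eta(f_r)|\leq C$ by Proposition \ref{normal}. Thus $|H(0)|\leq C+m'+m/3+m/6$, which proves \eqref{m2}.

Together, \eqref{m1} and \eqref{m2} bound $m$ independently of $t_2$.
\end{proof}

Lemma \ref{bochner}, (i) and (iii), now gives the following.

\begin{corollary}\label{K1}
Theorem \ref{schwarz}, (ii) holds, and every holomorphic map from $M$ to a manifold of type {\rm (K1)} is uniformly Lipschitz.
\end{corollary}

\begin{remark}\label{limit}
The conjecture for all $M$ would follow if Theorem \ref{closed} held for pluriclosed forms $\eta$. For these, the last term in \eqref{second} adds to $L_1N_\eta$ an integral over the interior of the disc involving $\partial\eta(W,f',\bar W)$. We do not know how to control it.
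\end{remark}

\section{Locally K\"ahler maps}\label{fib-sec}

In this section the closed form is only defined over a small ball in the base of a fibration. Since a disc of small area may have long thin tentacles, the main step is to show that a maximizing disc stays over that ball.

\begin{theorem}\label{lift}
Let $F:M\to X$ and $\pi:X\to Y$ be holomorphic maps between compact complex manifolds. If $\pi$ is locally K\"ahler and $\pi\circ F$ is uniformly Lipschitz, then $F$ is uniformly Lipschitz.
\end{theorem}

\begin{proof}
Set $\kappa:=F^*\omega_X$ and $u:=u_\kappa\geq0$. By Lemma \ref{bochner}, (i), it is enough to bound $u$. For $t_2<T$, let $U$ be the maximum of $u$ on $M\times[0,t_2]$. That lemma and \eqref{log} give $N_\kappa(f)\leq C(1+U)$ for all $t$-small discs with $t\leq t_2$.

Choose finitely many coordinate balls of radius $3$ in $Y$ with K\"ahler preimages in $X$, such that the concentric unit balls cover $Y$. Fix one of them, and let $p$ be the composition of $\pi\circ F$ with its coordinates. Pulling back a K\"ahler form and rescaling it, we obtain a closed form $\eta$ on $\{|p|<3\}\subset M$ such that
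$$
\kappa\leq\eta\leq C\kappa\quad\mbox{and}\quad\ddb|p|^2\leq C\omega_t\qquad\mbox{on }\{|p|\leq2\}.
$$
The second inequality is the hypothesis on $\pi\circ F$. Note that $\Box u\leq\tr_g\eta$ on $\{|p|\leq2\}$. The functional $\Psi_t$ of \S\ref{closed-sec} satisfies
$$
0\leq\Psi_t(f)\leq m:=C_1(1+U)
$$
for all $t$-small discs in $\{|p|\leq2\}$, where $C_1$ is independent of $t_2$.

Let $0<a_1<a$ and $t_1\geq t_0$ be constants to be chosen in this order, independently of $t_2$. Fix $x$ with $|p(x)|\leq1$ and put $K=m/a_1$. Let $(f,t)$ maximize $J$ among the pairs with $t\in[t_1,t_2]$, $f$ $t$-small, $f(0)=x$ and $|p\circ f|\leq2$. A maximizer exists by Proposition \ref{normal}. Since $J(f,t)\geq u(x,t_1)\geq0$, we have $A_t(f)\leq a_1$.

We claim that, if $a_1$ is small, then $\xi:=p\circ f$ satisfies $|\xi|\leq3/2$. We have $\int_\DD|\xi'|^2\leq Ca_1$. For small $a_1$, this integral is at most $1$ and $|\xi|<5/4$ on $\frac12\DD$. For $s\geq5/4$, let $\Omega_s$ be the component of $\{|\xi|<s\}$ containing $0$, which is simply connected by the maximum principle. Set
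$$
q(s):=\sigma_{\Omega_s}(\partial\Omega_s\cap\DD),\qquad\alpha(s):=\int_{\{|\xi|>s\}}|\xi'|^2 .
$$
The disc $f\circ\mu_{\Omega_s}$ is a competitor. By maximality and \eqref{cut},
$$
K\big(A_t(f)-A_t(f\circ\mu_{\Omega_s})\big)\leq\Psi_t(f)-\Psi_t(f\circ\mu_{\Omega_s})\leq m\,q(s),
$$
and hence
\begin{equation}\label{aq}
\alpha(s)\leq Ca_1q(s).
\end{equation}

For $\delta>0$, consider the function $\chi:=(|\xi\circ\mu_{\Omega_{s+\delta}}|-s)_+$ on $\DD$. It vanishes on $\frac12\DD$ by the classical Schwarz lemma, and its Dirichlet integral is at most $C\alpha(s)$. Its radial limit equals $\delta$ on a subset of $\partial\DD$ of normalized measure $q(s+\delta)$. The Poincar\'e inequality and the trace embedding $W^{1,2}(\DD)\to L^4(\partial\DD)$ give $\delta^4q(s+\delta)\leq C\alpha(s)^2$. Combining this with \eqref{aq}, we obtain
$$
\alpha(s+\delta)\leq C_2a_1\delta^{-4}\alpha(s)^2,
$$
where $C_2$ is independent of $a_1$, $t_1$ and $t_2$. Take $a_1\leq2^{-16}/C_2$ and $s_j=\frac32-2^{-j-2}$. By induction, $\alpha(s_j)\leq2^{-4j}$ for all $j\geq0$. So $\alpha(3/2)=0$, and the claim follows because $\xi$ is holomorphic and $|\xi(0)|\leq1$.

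Lemma \ref{maxp} now applies with $V=\{|p|<2\}$, and it gives $t=t_1$. Hence $\max J$ is bounded by a constant $C(t_1)$, independent of $x$ and $t_2$. Evaluating $J$ at constant discs, and letting $x$ and the chart vary, we find that
$$
U\leq C(t_1)+\frac{(n+1)C_1}{a_1}(T-t_1)(1+U).
$$
For $t_1$ close enough to $T$, this bounds $U$ independently of $t_2$.
\end{proof}

\begin{example}\label{lk}
The following maps between compact complex manifolds are locally K\"ahler.
\begin{enumerate}[(i)]
\item Fibre bundles with K\"ahler fibre, because they are locally products.
\item Locally projective morphisms, such as embeddings and blow-ups.
\item Maps whose fibres have dimension at most one. Indeed, choose a hypersurface germ transverse to each one-dimensional component of a fibre at a general point. Near the fibre, these germs define a line bundle which is ample on the fibre, so the map is locally projective.
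\end{enumerate}
\end{example}

\section{Coverings}\label{cover-sec}

Let $\wt X\to X$ be a regular covering of a compact complex manifold. Fix a smooth function $r\geq0$ on $\wt X$ with $dr$ bounded, comparable up to additive and multiplicative constants with the distance to a point. It can be obtained by smoothing the word length with an equivariant partition of unity.

By a {\it null current} on $\wt X$ we mean a nonzero positive current $\cca$ of bidimension $(1,1)$ such that
\begin{itemize}
\item $\cca(e^{br}\omega_X)<\infty$ for all $b>0$;
\item $\cca(\eta)=0$ for every bounded closed $(1,1)$-form $\eta$.
\end{itemize}

\begin{proposition}\label{null}
If a holomorphic map $F:M\to X$ is not uniformly Lipschitz, then every regular covering $\wt X$ of $X$ carries a null current.
\end{proposition}

\begin{proof}
Lift $F$ to a map $\wt M\to\wt X$, where $\wt M$ is a regular covering of $M$; we omit pull-backs from the notation. By Lemma \ref{bochner}, (i), $u:=u_{\omega_X}$ is unbounded. Choose $(x_j,t_j)$ such that
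$$
U_j:=u(x_j,t_j)=\max_{M\times[0,t_j]}u\to\infty,
$$
and lift the points $x_j$ to a fixed compact subset of $\wt M$. For bounded forms $\vartheta$ on $\wt X$, we set $\cca_j(\vartheta):=u_\vartheta(x_j,t_j)/U_j$. These functionals are positive and $\cca_j(\omega_X)=1$. By Theorem \ref{closed}, $\cca_j(\eta)\to0$ for every bounded closed $\eta$. It remains to prove that
\begin{equation}\label{tight}
\cca_j(\vartheta)\leq C_b\qquad\mbox{whenever }\vartheta\leq e^{br}\omega_X,
\end{equation}
with $C_b$ independent of $j$ and $\vartheta$. Indeed, no mass can then escape to infinity, so any weak limit of the $\cca_j$ is a null current.

The function $w:=r+u_{\ddb r}$ satisfies $\Box w=0$. By Theorem \ref{closed} and Lemma \ref{bochner}, (ii), there is $B$ such that $|w-r|\leq B$ and $|\partial w|_g^2\leq B$ on $[0,T)$. On $\wt M\times[0,t_j]$, we set
$$
y:=u/U_j\in[0,1],\qquad H:=1+4y-y^2\in[1,4],\qquad E:=\exp(bw+9b^2Bt).
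$$
Then $\Box E\geq8b^2BE$ and $\Box H\geq2\tr_g\omega_X/U_j+2|\partial y|^2$. Moreover,
$$
2|\langle\partial E,\partial H\rangle|\leq8bE|\partial w||\partial y|\leq E\,(2|\partial y|^2+8b^2B).
$$
Therefore $\Box(EH)\geq2E\tr_g\omega_X/U_j$. The maximum principle gives $u_\vartheta\leq e^{bB}U_jEH$, and \eqref{tight} follows by evaluating at $(x_j,t_j)$.
\end{proof}

\begin{corollary}\label{K2}
Every holomorphic map from $M$ to a manifold of type {\rm (K2)} is uniformly Lipschitz.
\end{corollary}

\begin{proof}
Let $\cca$ be a null current on the covering in (K2), and let $\chi_R$ be a cutoff of the form $\chi(r-R)$. Then $\cca(\ddb(\chi_R\varphi))=0$, and letting $R\to\infty$ we get $\cca(\ddb\varphi)=0$. So $\cca$ vanishes on a K\"ahler form, which is impossible.
\end{proof}

\begin{example}\label{ex}
Every K\"ahler manifold is of type (K1). So is every manifold with a metric of semipositive bisectional curvature, since $\kappa$ can be taken to be its Chern Ricci form. This includes all compact homogeneous complex manifolds, because their tangent bundles are globally generated. On a compact Lie group we have $\pi_2=0$, so $\trat=\infty$.

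Every compact complex affine manifold is of type (K2). Indeed, one takes $\eta=0$ and $\varphi=|\operatorname{dev}|^2$ on the universal covering, where $\operatorname{dev}$ is the developing map. This function has exponential growth because the holonomy group is generated by finitely many affine maps. Inoue surfaces \cite{Ino} and Oeljeklaus--Toma manifolds are affine.
\end{example}

\section{Maps to surfaces}\label{surf-sec}

We refer to \cite{BHPV} for the classification of surfaces. A non-K\"ahler surface has algebraic dimension $1$ or $0$. In the first case it is an elliptic fibration over a curve. In the second case it is of class VII, with
$$
b_1=h^{0,1}=1,\qquad h^{1,0}=h^{0,2}=0,
$$
and the same holds for its finite coverings.

Let $X$ be a non-K\"ahler surface of algebraic dimension $0$, and let $\wt X$ be its infinite cyclic covering, with deck generator $\gamma$. Fix a smooth real function $\psi$ on $\wt X$ with $\gamma^*\psi=\psi+1$. We need the following theorem of Brunella \cite{Bru}: {\it if $\wt X$ carries a nonconstant positive pluriharmonic function $\Phi$ with $\gamma^*\Phi=\lambda\Phi$ for some $\lambda>0$, then $X$ is a possibly blown up Inoue surface.}

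The next lemma uses arguments of Buchdahl \cite{Buc} and Lamari \cite{Lam}.

\begin{lemma}\label{exact}
Let $\cca$ be a positive $(1,1)$-current on $X$ which vanishes on all smooth closed $(1,1)$-forms. Then $\cca=\ddb(c\psi+\varphi)$ for some $c\in\RR$ and some distribution $\varphi$ on $X$.
\end{lemma}

\begin{proof}
Let $\eta$ be a smooth real $(1,1)$-form which pairs nonnegatively with all pluriclosed metrics. By \cite[Lemme 3.3]{Lam}, $\eta+\ddb\chi\geq0$ for some distribution $\chi$. Given $\delta>0$, Demailly's regularization \cite{Dem} replaces $\chi$ by a function with analytic singularities, with a loss of $\delta\omega_X$ in positivity. We subtract the divisorial part, remove the remaining isolated poles by taking a maximum with a local strictly plurisubharmonic function, and smooth. The result is a smooth closed form $\beta$ with $\eta+\beta\geq-2\delta\omega_X$. Hence $\cca(\eta)\geq0$. By the Hahn--Banach theorem, $\cca$ is the weak limit of a net of pluriclosed metrics $\omega_\nu$.

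Aeppli cohomology is finite dimensional and dual to Bott--Chern cohomology, so $[\omega_\nu]\to0$. Write $\omega_\nu=\beta_\nu+\bar\partial\alpha_\nu+\partial\bar\alpha_\nu$, where $\beta_\nu\to0$ in a fixed finite dimensional space of pluriclosed forms. By Stokes' theorem,
$$
0\leq\int\omega_\nu^2=\int\beta_\nu\wedge(2\omega_\nu-\beta_\nu)-2\int\partial\alpha_\nu\wedge\overline{\partial\alpha_\nu}.
$$
Thus $\partial\alpha_\nu\to0$ in $L^2$. Since $\partial\omega_\nu=\partial\beta_\nu-\bar\partial\partial\alpha_\nu$, the current $\cca$ is closed.

As $h^{0,2}=0$, every class in $H^2(X,\RR)$ is represented by a closed $(1,1)$-form, so $\cca=d\sigma$ for a real current $\sigma$. Its $(0,1)$-part is $\bar\partial$-closed. The class of $\bar\partial\psi$ is nonzero because $h^{1,0}=0$, so it spans $H^{0,1}(X)$. Therefore $\sigma^{0,1}=\bar\partial(c'\psi+\varphi')$, and the lemma follows.
\end{proof}

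\begin{proposition}\label{inoue}
If $\wt X$ carries a null current, then $X$ is a possibly blown up Inoue surface.
\end{proposition}

\begin{remark}
The proof uses principal eigenvalues of twisted Laplacians, a tool introduced for such surfaces in \cite{AD}. It does not use the existence of global spherical shells.
\end{remark}

\begin{proof}
Let $\cca$ be a null current, and fix a pluriclosed metric $h$ on $X$. For $s\in\CC$, we define a current and two operators on $X$ by
$$
\cca(s):=\sum_{j\in\ZZ}(\gamma^j)^*(e^{-s\psi}\cca),\qquad
D_s\varphi:=e^{-s\psi}\ddb(e^{s\psi}\varphi),\qquad P_s:=\tr_hD_s.
$$
By the decay of $\cca$, the map $s\mapsto\cca(s)$ is entire, with values in the Sobolev space $W^{-3,2}$.

Lemma \ref{exact} applies to the push-forward of $\cca$ to $\wt X/\langle\gamma^m\rangle$. So
$$
\cca_m:=\sum_{j\in\ZZ}(\gamma^{jm})^*\cca=\ddb(c_m\psi+\varphi_m),
$$
where $\varphi_m$ is $\gamma^m$-invariant. If $e^{sm}=1\neq e^s$, then
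$$
e^{s\psi}\cca(s)=\sum_{j=0}^{m-1}e^{-sj}(\gamma^j)^*\cca_m=\ddb\sum_{j=0}^{m-1}e^{-sj}(\gamma^j)^*\varphi_m .
$$
Hence $\cca(s)$ is in the range of $D_s$ for all $s\in2\pi\im(\QQ\setminus\ZZ)$.

The operators $P_s$ form a holomorphic Fredholm family of index zero, and $P_{\pi\im}$ is injective by the maximum principle on $\wt X/\langle\gamma^2\rangle$. So $\varphi(s):=P_s^{-1}\tr_h\cca(s)$ is meromorphic on $\CC$. By the identity theorem,
\begin{equation}\label{Ds}
D_s\varphi(s)=\cca(s)\qquad\mbox{for all $s$ outside the poles}.
\end{equation}

For real $s$, let $\lambda(s)$ be the principal eigenvalue of $P_s$. It is simple and depends analytically on $s$, and both $P_s$ and its adjoint have positive eigenfunctions for it. We have $\lambda(0)=0$, and differentiating the eigenvalue equation gives
$$
\lambda'(0)\int\omega_h^2=2\int\ddb\psi\wedge\omega_h.
$$
This is nonzero, since $c_1\int\ddb\psi\wedge\omega_h$ is the mass of $\cca_1$. So $\lambda<0$ on one side of $0$. Whenever $\lambda(s)<0$, the eigenfunction defines a positive superharmonic function on $\wt X$ which $\gamma$ multiplies by $e^s$, and the weak Harnack inequality bounds $|s|$. Thus $\lambda(s_0)=0$ for some real $s_0\neq0$.

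The nonzero positive measure $\tr_h\cca(s_0)$ is not in the range of $P_{s_0}$, because the kernel of the adjoint contains a positive function. So $\varphi(s)$ has a pole at $s_0$. By \eqref{Ds}, its leading coefficient $\varphi_*$ satisfies $D_{s_0}\varphi_*=0$. In particular $\varphi_*$ lies in the kernel of $P_{s_0}$, so it is positive up to a constant factor. Brunella's theorem now applies to $\Phi=e^{s_0\psi}\varphi_*$.
\end{proof}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{schwarz}]
Part (ii) is contained in Corollary \ref{K1}. For part (i), let $\kca'$ be the class of all $X$ such that every holomorphic map to $X$, from any compact pluriclosed flow with $T<\trat$, is uniformly Lipschitz.

This class contains the manifolds of types (K1) and (K2), by Corollaries \ref{K1} and \ref{K2}. It is closed under (K5) by Theorem \ref{lift}, and it is clearly closed under products. It is also closed under free finite quotients, since the flow lifts to any finite covering of $M$ with the same value of $\trat$.

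It follows from Examples \ref{lk} and \ref{ex} that $\kca'$ contains K\"ahler surfaces, elliptic surfaces, and Inoue surfaces with their blow-ups. All other surfaces belong to $\kca'$ by Propositions \ref{null} and \ref{inoue}. Therefore $\kca\subset\kca'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $T_{\max}<\trat$. Theorem \ref{schwarz}, (i), applied to the identity of $M$, gives $\omega_t\geq c\,\omega_0$ on $[0,T_{\max})$. By the regularity theorem stated in \S\ref{preli}, the flow extends past $T_{\max}$, a contradiction.
\end{proof}

\section{Appendix: Families of discs}\label{app}

We construct here the families used in Lemma \ref{heat}. Two published results are needed.
\begin{itemize}
\item If $f:\overline\DD\to M$ is continuous and holomorphic on $\DD$, then a neighbourhood of its graph in $\CC\times M$ is biholomorphic, over $\CC$, to an open subset of $\CC\times\CC^n$ \cite[Theorem 1.2]{For}.
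\item If $H$ is a smooth positive definite Hermitian matrix function on $\partial\DD$, then $P^*HP=I$ on $\partial\DD$ for some smooth $P:\overline\DD\to\mathrm{GL}_n(\CC)$ which is holomorphic on $\DD$ (apply \cite[Theorem 8.1.1]{PS} to $H^{1/2}$).
\end{itemize}

\begin{lemma}\label{family}
Let $f$ be a regular disc, $g$ a smooth Hermitian metric and $k\geq1$. Then $f$ is continuous on $\overline\DD$, and the following exist.
\begin{enumerate}[{\rm (i)}]
\item A holomorphic frame $v_1,\dots,v_n$ of $f^*TM$, continuous on $\overline\DD$ and unitary on $\partial\DD$, whose Gram matrix is in $W^{1,2}(\DD)$.
\item Holomorphic families $f^j_w$, defined for small $w$ and jointly continuous up to $\partial\DD$, with the same $(k-1)$-jet at $0$ as $f$, such that $f^j_0=f$ and $\partial_wf^j_w|_{w=0}=z^kv_j$.
\end{enumerate}
The integrals $A_t(f^j_w)$ and $N_\eta(f^j_w)$ are smooth in $w$ and can be differentiated under the integral sign.
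\end{lemma}

\begin{proof}
For some $c>0$, $f$ maps each disc of center $z$ and radius $c(1-|z|)$ into a coordinate ball. The mean value inequality and the area bound on annuli give $|f'(z)|^2\leq C/(1-|z|)$. So $f$ is H\"older continuous on $\overline\DD$.

By the first result above, $f(z)=\Phi(z,\phi(z))$, where $\phi:\overline\DD\to\CC^n$ is continuous and holomorphic on $\DD$, the map $\Phi(z,\xi)$ is holomorphic near the graph of $\phi$, and $\partial_\xi\Phi$ is invertible. The means of $|\phi'|^2$ on circles increase with the radius, so the area bound on annuli shows that $\phi'$ is in the Hardy space $H^2$. The Gram matrix $H$ of the frame $\partial_\xi\Phi(z,\phi(z))$ therefore belongs to $W^{1,2}(\DD)$, and its restriction to the circle belongs to $W^{1,2}(\partial\DD)$.

Approximate $H$ in $W^{1,2}(\partial\DD)$ by smooth matrices $H_\nu$, and factor these as $P_\nu^*H_\nu P_\nu=I$. The matrices $P_\nu^{\pm1}$ are uniformly bounded on $\partial\DD$, and hence on $\DD$. If a dot denotes the angular derivative, then $Z_\nu:=P_\nu^{-1}\dot P_\nu$ has only positive Fourier modes, and
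$$
Z_\nu+Z_\nu^*=-P_\nu^*\dot H_\nu P_\nu .
$$
So $\dot P_\nu$ is bounded in $L^2(\partial\DD)$. A subsequence of $P_\nu$ converges uniformly to an invertible holomorphic matrix $P$ with $P'\in H^2$ and $P^*HP=I$ on $\partial\DD$.

If $P_j$ is the $j$-th column of $P$, we set
$$
v_j:=\partial_\xi\Phi(z,\phi(z))P_j,\qquad f^j_w(z):=\Phi\big(z,\phi(z)+wz^kP_j(z)\big).
$$
The last assertion follows by dominated convergence, since $P$ is bounded and $\phi',P'\in L^2(\DD)$.
\end{proof}

\end{document}
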